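\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks

\def\pd{\partial}
\def\re{\mathbb{R}}
\def\ep{\varepsilon}
\newcommand{\Dg}{\Delta_g}
\newcommand{\dg}{\nabla_g}
\newcommand{\Tc}{\Theta_c}

\title[Optimal Hessian estimates]{Optimal Hessian estimates for Lagrangian mean curvature type equations with critical and supercritical phase}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the interior estimate $|D^2u(0)|\le C\exp(C\|Du\|_\infty^2)$ for the equation $\sum\arctan\lambda_i=\Theta(x,u,Du)\ge(n-2)\frac\pi2$, assuming that $\Theta$ is Lipschitz and that $\tan(\Theta-(n-1)\frac\pi2)$ is convex in the gradient variable. The exponent $2$ is optimal, and the convexity condition is necessary among analytic phases. In particular, convexity of $\Theta$ itself is not sufficient, and Hessian estimates fail for translators of the Lagrangian mean curvature flow with phase between $(n-2)\frac\pi2$ and $(n-1)\frac\pi2$. For the special Lagrangian equation with critical or supercritical phase, we prove the optimal estimate $|D^2u(0)|\le C\exp(C\|Du\|_\infty)$ in every dimension $n\ge3$, with $C=C(n)$.
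\end{abstract}

\maketitle

\section{Introduction}

A \textit{Lagrangian mean curvature type equation} is an equation of the form
\begin{equation}\label{slag}
F(D^2u):=\sum_{i=1}^n\arctan\lambda_i=\Theta(x,u,Du),
\end{equation}
where $\lambda_1\ge\dots\ge\lambda_n$ denote the eigenvalues of $D^2u$. The left side is the phase of the Lagrangian graph $L=\{(x,Du(x))\}\subset\mathbb C^n$, whose mean curvature vector is $J\dg\Theta$ \cite{HL}. For constant $\Theta$, the graph is minimal and \eqref{slag} is the \textit{special Lagrangian equation}. The value $\Tc=(n-2)\frac\pi2$ is called the \textit{critical phase}, and larger values are called \textit{supercritical}.

Phases depending on $u$ and $Du$ arise from self-similar solutions of the Lagrangian mean curvature flow. The potentials of \textit{shrinkers} and \textit{expanders}, of \textit{translators}, and of \textit{rotators} satisfy, respectively,
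\begin{align}
F(D^2u)&=s_1+s_2(x\cdot Du-2u),\label{s}\\
F(D^2u)&=\gamma_1+\gamma_2\cdot x+\gamma_3\cdot Du,\label{tran}\\
F(D^2u)&=r_1+\tfrac{r_2}{2}(|x|^2+|Du|^2).\label{rot}
\end{align}
For $n\ge3$ and $C^2$ phases $\Theta(x,z,p)\ge\Tc$ that are convex in $p$, Bhattacharya-Shankar-Wall-Yepez \cite[Theorem 1.1]{BSWY} state the estimate
\begin{equation}\label{old}
|D^2u(0)|\le C_1\exp\big[C_2\|Du\|_{L^\infty(B_R)}^{2n+3}/R^{2n+3}\big].
\end{equation}
In this paper we find the optimal exponent in \eqref{old}, and the condition on the gradient dependence of $\Theta$ under which such an estimate holds.

\subsection*{Notation} We use the following conventions.
\begin{itemize}
\item[I.] $B_R\subset\re^n$ is the open ball of radius $R$ about $0$, and $|D^2u|$ is the operator norm. We write $M=\|Du\|_{L^\infty(B_R)}/R$.
\item[II.] Let $\Gamma_R=B_R\times u(B_R)\times P$, where $P$ is the convex hull of $Du(B_R)$. The phase is a function $\Theta:\Gamma_R\to[\Tc,n\frac\pi2]$. Negative phases are treated by replacing $u$ with $-u$.
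\item[III.] The first structure condition is that, on $\Gamma_R$,
\begin{equation}\label{lip}
|\Theta(x,z,p)-\Theta(\tilde x,\tilde z,\tilde p)|\le\nu_x|x-\tilde x|+\nu_z|z-\tilde z|+\nu_p|p-\tilde p|.
\end{equation}
The second is that, for each $(x,z)$,
\begin{equation}\label{conv}
p\mapsto f(x,z,p):=\tan\big(\Theta(x,z,p)-(n-1)\tfrac\pi2\big)\quad\text{is convex on }P.
\end{equation}
Here $f$ takes values in $[-\infty,\infty]$, and convexity means that the epigraph is convex. In particular, \eqref{conv} holds whenever $\Theta$ does not depend on $p$.
\end{itemize}
\medskip

We now state our results.

\begin{theorem}[Hessian Estimates for Variable Phase]\label{main1}
Let $n\ge2$ and let $u\in C^2(B_R)$ solve \eqref{slag}, where $\Theta\ge(n-2)\frac\pi2$ satisfies \eqref{lip} and \eqref{conv}. Then
\[
|D^2u(0)|\le2\exp\Big[C(n)\big((1+R\nu_x)M+(1+R^2\nu_z+R\nu_p)M^2\big)\Big].
\]
\end{theorem}

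\begin{remark}\label{rem1}
Where $\Theta$ is $C^2$ and $\Tc<\Theta<n\frac\pi2$, condition \eqref{conv} reads
\[
D^2_p\Theta\ge2\cot(\Theta-\Tc)\,D_p\Theta\otimes D_p\Theta .
\]
This is weaker than convexity of $\Theta$ in $p$ when $\Theta>(n-1)\frac\pi2$, and stronger when $\Theta<(n-1)\frac\pi2$.
\end{remark}

\begin{corollary}\label{cor}
Let $u\in C^2(B_R)$ solve \eqref{s} or \eqref{tran}, with $F(D^2u)\ge(n-1)\frac\pi2$. Then $|D^2u(0)|\le C\exp(CM^2)$, where $C$ depends on $n$ and on $R^2|s_2|$, respectively on $R|\gamma_2|$ and $R|\gamma_3|$. For \eqref{rot} with $r_2\ge0$, the same holds with $M^3$ in place of $M^2$ and $C=C(n,R^2r_2)$.
\end{corollary}

For constant phase the exponent drops to $1$.

\begin{theorem}[Hessian Estimates for Constant Phase]\label{main2}
Let $n\ge3$ and let $u$ be a smooth solution of $F(D^2u)=\Theta$ in $B_R$, where $\Theta$ is a constant with $|\Theta|\ge(n-2)\frac\pi2$. Then
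\[
|D^2u(0)|\le C(n)\exp\big[C(n)\|Du\|_{L^\infty(B_R)}/R\big].
\]
\end{theorem}

Condition \eqref{conv} and both exponents are sharp.

\begin{theorem}[Sharpness]\label{main3}
Let $n\ge2$.
\begin{itemize}
\item[(a)] Let $\Theta$ be real analytic near $(x_0,z_0,p_0)$. Suppose that at this point $\Tc<\Theta<n\frac\pi2$ and $D_p^2f$ has a negative eigenvalue. Then, for every neighborhood $\mathcal O$ of $(x_0,z_0,p_0)$, there are analytic solutions $u_\ep$ of \eqref{slag} on one fixed ball about $x_0$ such that $(x,u_\ep,Du_\ep)\in\mathcal O$ on that ball and $|D^2u_\ep(x_0)|\to\infty$ as $\ep\to0$.
\item[(b)] There are a smooth phase $\Theta(x,z)\in((n-1)\frac\pi2,n\frac\pi2)$ on $B_1\times\re$, with bounded derivatives of every order, and smooth solutions $u_\ep$ of \eqref{slag} on $B_1$, such that $M_\ep=\|Du_\ep\|_{L^\infty(B_1)}\to\infty$ and $|D^2u_\ep(0)|\ge\exp(M_\ep^2/4)$.
\item[(c)] For $n\ge3$ and each constant $\Theta\in[\Tc,n\frac\pi2)$, there are smooth solutions on $B_1$ with $M_\ep\to\infty$ and $|D^2u_\ep(0)|\ge\exp(cM_\ep)$, where $c=c(n,\Theta)>0$.
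\end{itemize}
\end{theorem}

\begin{remark}\label{rem2}
Part (a) applies at the origin to the translator equation
\[
F(D^2u)=\gamma_1+u_1,\qquad (n-2)\tfrac\pi2<\gamma_1<(n-1)\tfrac\pi2,
\]
whose phase is linear in $p$. Hence \cite[Theorem 1.1, Corollary 1.1]{BSWY} and \cite[Theorems 1.1, 1.2]{BW2} do not hold as stated in this range of phases, and the change of hypothesis in Theorem \ref{main1} cannot be avoided. We locate the discrepancy in Section \ref{sec-rem}.
\end{remark}

For the special Lagrangian equation with $|\Theta|\ge\Tc$, Hessian estimates are due to Warren-Yuan \cite{WY2,WY9,WY10} in dimensions two and three, and to Wang-Yuan \cite{WaY} in general. The exponent in \cite{WaY} is $2n-2$, and $2n-4$ at the critical phase. A linear exponent was obtained in dimension two \cite{WY2}; it corresponds to the gradient estimate of Bombieri-De Giorgi-Miranda \cite{BDM} for minimal hypersurfaces. Shankar \cite{Sh} gave a doubling proof of the Hessian bound, and Chen-Warren-Yuan \cite{CWY} treated convex solutions. Below the critical phase there is no estimate, by the examples of Nadirashvili-Vl\u{a}du\c{t} \cite{NV} and Wang-Yuan \cite{WdY}.

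For phases $\Theta(x)$ of class $C^{1,1}$, see Bhattacharya \cite{AB}, Bhattacharya-Mooney-Shankar \cite{BMS}, and Lu \cite{Lu}. Lipschitz phases $\Theta(x)$ were treated by Zhou \cite{Zhou} in the supercritical case and by Ding \cite{Ding} in the critical case. Ding's proof uses geometric measure theory and gives a bound that is not explicit. He also shows that the Lipschitz condition cannot be weakened. The corresponding gradient estimate is due to Chen-Zhou-Zhu \cite{CZZ}. Theorem \ref{main1} contains an explicit form of Ding's estimate. For general phases $\Theta(x,u,Du)$, Bhattacharya-Shankar \cite{BS} studied the regularity of convex viscosity solutions, and Bhattacharya-Wall \cite{BW1} proved Hessian estimates for $\Theta\ge(n-1)\frac\pi2$. These two papers are not affected by Remark \ref{rem2}.

\medskip

We now describe the proofs. Theorem \ref{main1} follows from a three-point maximum principle. This method was introduced by Hung-Liu-Trudinger \cite{HLT} for the quadratic Hessian and Monge-Amp\`ere equations, and was adapted to Hessian quotients by Lu-Yan \cite{LY}. In our setting, a logarithmic modulus makes the phase at the middle point of a segment of length $r$ exceed the phase allowed by the endpoints by a large multiple of $r$. This gain absorbs the variation of a Lipschitz phase. Condition \eqref{conv} enters through the concavity of the tangent of the phase, a property found by Takahashi \cite{Tak}.

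The proof of Theorem \ref{main2} is integral. As in \cite{WaY}, it uses a Jacobi inequality and the divergence structure of the functions $\sigma_j(D^2u)$. There are three further ingredients. First, the Dirichlet energy of the coordinates $x_i$ on a unit ball of $L$ is bounded independently of $M$. Second, an anisotropic Sobolev inequality and a De Giorgi iteration show that $\lambda_{n-2}\le e^{CM}$ outside a set of exponentially small capacity. Outside this set, a Lewy-Yuan rotation \cite{Y} by an exponentially small angle produces a positive superharmonic function, even though the rotated phase may be subcritical. Third, where this function is small, $L$ is almost ruled by vertical lines of one fixed direction. We integrate along these lines, which have length at most $CM$, in the spirit of \cite{BDM}.

\subsection*{Organization} Section \ref{sec-prel} collects algebraic facts and proves the Jacobi inequality. Theorem \ref{main1} and Corollary \ref{cor} are proved in Section \ref{sec-var}, Theorem \ref{main3} in Section \ref{sec-ex}, and Theorem \ref{main2} in Section \ref{sec-const}.

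\section{Preliminaries}\label{sec-prel}

For a symmetric matrix $A$ with eigenvalues $\lambda_1\ge\dots\ge\lambda_n$, put
\[
\alpha_i=\operatorname{arccot}\lambda_i\in(0,\pi),\qquad\bar\alpha=\pi-\alpha_n .
\]
Then $\alpha_1\le\dots\le\alpha_n$, and $F(A)\ge\Tc+\delta$ is equivalent to
\begin{equation}\label{angles}
\bar\alpha\ge\delta+\alpha_1+\dots+\alpha_{n-1}.
\end{equation}
We will often use that $\sum\tan t_j\le\tan\sum t_j$ when $t_j\ge0$ and $\sum t_j<\frac\pi2$.

Let $\sigma_j$ be the elementary symmetric functions of the eigenvalues. The Newton tensors are $T_0=I$ and $T_j=\sigma_jI-T_{j-1}A$. Their eigenvalues are the numbers $\sigma_j(\lambda|i)$, where $(\lambda|i)$ is $\lambda$ with $\lambda_i$ deleted. They are divergence free when $A$ is a Hessian.

\begin{lemma}\label{alg}
Let $F(A)\ge\Tc+\delta$ with $\delta\ge0$. Then
\begin{enumerate}
\item $|\lambda_n|\le\lambda_{n-1}$, and $\sigma_j\ge0$ for $j\le n-1$.
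\end{enumerate}
If $n\ge3$, then also
\begin{enumerate}
\item[(2)] $T_j\ge0$ for $j\le n-2$, and $\sigma_{n-2}\ge\lambda_1\cdots\lambda_{n-2}$;
\item[(3)] $T_{n-2}+\sin\delta\;T_{n-1}\ge0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is proved in \cite[Section 2]{WaY}. The vector $(\lambda|i)$ has phase at least $(n-3)\frac\pi2$, so (1) in dimension $n-1$ gives $T_j\ge0$ for $j\le n-2$. In particular
\[
\sigma_{n-2}=\lambda_1\sigma_{n-3}(\lambda|1)+\sigma_{n-2}(\lambda|1)\ge\lambda_1\sigma_{n-3}(\lambda|1),
\]
and (2) follows by induction on $n$. For (3), note that $\sigma_{n-1}(\lambda|i)$ is negative only if $i<n$ and $\lambda_n<0$. In that case $\bar\alpha<\frac\pi2$, and by \eqref{angles},
\[
\frac{\sigma_{n-2}(\lambda|i)}{|\sigma_{n-1}(\lambda|i)|}=\tan\bar\alpha-\sum_{j\ne i,n}\tan\alpha_j\ge\tan\delta\ge\sin\delta.\qedhere
\]
\end{proof}

The next lemma is a form of the tan-concavity property of \cite{Tak}. The convexity of the superlevel sets goes back to Yuan \cite{Y}. We include a short proof.

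\begin{lemma}\label{concave}
The set $\{F>\Tc\}$ is convex, and $G=\tan(F-(n-1)\frac\pi2)$ is concave on it. Consequently $\{F\ge c\}$ is convex for every $c\ge\Tc$.
\end{lemma}

\begin{proof}
Write $G_n(\lambda)=\cot(\alpha_1+\dots+\alpha_n)$ on $\{\sum\alpha_i<\pi\}$, with $\lambda\in\re^n$ unordered. Then $G_1=\lambda_1$ and $G_n=\Phi(G_{n-1},\lambda_n)$, where the domain of $G_n$ is $\{G_{n-1}+\lambda_n>0\}$ and
\[
\Phi(s,t)=\frac{st-1}{s+t}=\frac{s+t}4-\frac{(s-t)^2+4}{4(s+t)}.
\]
On $\{s+t>0\}$, the function $\Phi$ is concave and increasing in each variable. By induction, $G_n$ is concave on a convex domain. A symmetric concave function of the eigenvalues is a concave function of the matrix \cite{Davis}. The case $c=\Tc$ of the last assertion follows by taking the closure.
\end{proof}

For the rest of this section, $n\ge3$ and $u$ is a smooth solution with constant phase $\Theta=\Tc+\delta$, $\delta\ge0$. Such a solution is real analytic. The induced metric on $L$ is $g=I+(D^2u)^2$, and we write
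\[
dv_g=V\,dx,\qquad V=\sqrt{\det g},\qquad \tau=\operatorname{tr}g^{-1}=\sum_i\sin^2\alpha_i .
\]
Since $L$ is minimal, $\Dg=g^{ij}\pd_{ij}$, and the functions $x_a$ and $u_a$ are harmonic. Moreover,
\begin{equation}\label{coords}
\begin{gathered}
\langle\dg x_a,\dg x_b\rangle=g^{ab},\qquad\langle\dg u_a,\dg u_b\rangle=\delta_{ab}-g^{ab},\\
\langle\dg u_a,\dg x_b\rangle=\langle\dg x_a,\dg u_b\rangle .
\end{gathered}
\end{equation}
At a point where $D^2u$ is diagonal, put $h_{ijl}=\sqrt{g^{ii}g^{jj}g^{ll}}\,u_{ijl}$. Differentiating the equation along a constant vector $e$ gives, at such a point,
\begin{equation}\label{diff}
\sum_jg^{jj}u_{ejj}=0,\qquad\Dg u_{ee}=\sum_{j,l}(\lambda_j+\lambda_l)g^{jj}g^{ll}u_{ejl}^2 .
\end{equation}

Let $D(x_0)=\{x:|x-x_0|^2+|Du(x)-Du(x_0)|^2<1\}$. The mean value inequality on minimal submanifolds \cite[Theorem 3.4]{MS} states that $|B_1|\,\phi(x_0)\le\int_{D(x_0)}\phi\,dv_g$ if $\phi\ge0$ is continuous and weakly subharmonic near $\overline{B_1(x_0)}$. If $w>0$ is continuous and weakly superharmonic there, then the choice $\phi=(2-w/w(x_0))_+$ gives
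\begin{equation}\label{mvi}
v_g\big(D(x_0)\cap\{w<2w(x_0)\}\big)\ge\tfrac12|B_1|.
\end{equation}

\subsection{Jacobi Inequality}
Put
\[
k=n-2,\qquad b_i=\log\sqrt{1+\lambda_i^2},\qquad b=b_1+\dots+b_k .
\]
By \eqref{angles}, $\alpha_{n-1}<\frac\pi2$ and $\alpha_k\le\frac\pi3$, so $\lambda_k\ge1/\sqrt3$. Wang-Yuan \cite{WaY} prove a Jacobi inequality for $b_1+\dots+b_m$ at points where $\lambda_1=\dots=\lambda_m$, and Ding \cite{Ding} studies such sums under a spectral gap condition. We need a version without either restriction that controls each $\dg b_i$ separately. For $n=3$, compare \cite{WY9,WY10}.

\begin{lemma}\label{jac}
In the sense of distributions, $\Dg b\ge\frac13\sum_{i\le k}|\dg b_i|^2$. Consequently $e^{-b/(3k)}$ is superharmonic, and every compactly supported Lipschitz function $\phi$ satisfies
\begin{equation}\label{hardy}
\int\phi^2|\dg b_k|^2dv_g\le36k\int|\dg\phi|^2dv_g .
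\end{equation}
\end{lemma}

\begin{proof}
Let $\chi$ be smooth and nondecreasing, with $\chi(t)=\log\sqrt{1+t^2}$ for $t\ge\frac12$. Then $b$ is the maximum, over all $k$-planes, of the trace of the smooth matrix $\chi(D^2u)$ on the plane. So $b$ is locally semiconvex, and the singular part of the measure $\Dg b$ is nonnegative. It therefore suffices to prove the inequality almost everywhere.

By analyticity, the multiplicities of the eigenvalues are locally constant outside a closed null set. At a point outside this set, diagonalize $D^2u$. The $\lambda_i$ are smooth nearby, $u_{ijl}=0$ whenever $i\ne j$ and $\lambda_i=\lambda_j$, and
\[
\pd_l\lambda_i=u_{iil},\qquad\pd_{ll}\lambda_i=u_{iill}+2\sum_{j:\lambda_j\ne\lambda_i}\frac{u_{ijl}^2}{\lambda_i-\lambda_j}.
\]
With \eqref{diff}, this gives $|\dg b_i|^2=\lambda_i^2\sum_lh_{iil}^2$ and
\[
\Dg b_i=(1+\lambda_i^2)\sum_lh_{iil}^2+2\lambda_i\sum_{j:\lambda_j\ne\lambda_i}\sum_l\frac{1+\lambda_i\lambda_j}{\lambda_i-\lambda_j}h_{ijl}^2 .
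\]
Define a symmetric array $c_{ij}$ by
\[
c_{ii}=\tfrac23\lambda_i^2\ \ (i\le k),\quad c_{ij}=\lambda_i\lambda_j\ \ (i<j\le k),\quad c_{ij}=\lambda_i\cot(\alpha_j-\alpha_i)\ \ (i\le k<j),
\]
and $c_{ij}=0$ for $i,j>k$. If $c_{ij}=+\infty$, then $h_{ijl}=0$ for all $l$, and we omit the corresponding terms. Summing over $i\le k$, we obtain
\begin{gather*}
\Dg b-\frac13\sum_{i\le k}|\dg b_i|^2\ge\sum_{i,j,l}c_{ij}h_{ijl}^2=2\sum_{i<j<l}(c_{ij}+c_{il}+c_{jl})h_{ijl}^2+\sum_lQ_l,\\
Q_l=c_{ll}h_{lll}^2+\sum_{j\ne l}(c_{jj}+2c_{jl})h_{jjl}^2 .
\end{gather*}
The only entries that can be negative are $c_{in}=-\lambda_i\cot(\bar\alpha+\alpha_i)$ with $i\le k$, and they can be negative only if $\lambda_n<0$. So assume $\lambda_n<0$.

By \eqref{angles}, the angle $\bar\alpha+\alpha_i<\pi$ is at least $3\alpha_i$, at least $2\alpha_j$ for each $j\le k$, and at least $\alpha_{n-1}-\alpha_i$. Since $\cot t$ and $t\cot t$ decrease on $(0,\pi)$,
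\[
c_{in}\ge-\tfrac13\lambda_i^2,\qquad c_{in}\ge-\tfrac12\lambda_i\lambda_j\ \ (j\le k),\qquad c_{in}\ge-c_{i,n-1}.
\]
Hence $c_{ij}+c_{in}+c_{jn}\ge0$ for all $i<j<n$, and $Q_{n-1},Q_n\ge0$.

Now let $l\le k$. Only the coefficient $2c_{ln}$ of $h_{nnl}^2$ in $Q_l$ can be negative, and in that case $\bar\alpha+\alpha_l<\frac\pi2$. For $j<n$, let $a_j>0$ be the coefficient of $h_{jjl}^2$. By \eqref{angles},
\[
\sum_{j<n}\frac{2\lambda_l}{a_j}\le3\tan\alpha_l+\sum_{j\le k,\,j\ne l}\tan\alpha_j+\tan(\alpha_{n-1}-\alpha_l)\le\tan(\bar\alpha+\alpha_l).
\]
Since $h_{nnl}=-\sum_{j<n}h_{jjl}$, the Cauchy-Schwarz inequality gives $Q_l\ge0$. This proves the first assertion. The other two follow from $|\dg b|^2\le k\sum_{i\le k}|\dg b_i|^2$, using the test function $\phi^2$ for \eqref{hardy}.
\end{proof}

\section{Proof of the Hessian Estimates for Variable Phase}\label{sec-var}

\begin{proof}[Proof of Theorem \ref{main1}]
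Replacing $u$ by $u(Rx)/R^2$, we may assume $R=1$. Set
\[
m=8M,\qquad K=4+16\big[\nu_x+(\nu_z+2\nu_p+20n)M\big],\qquad\ep=K^{-1}e^{-2KM},
\]
and $\omega(r)=K^{-1}\log(1+r/\ep)$. For $|x|\le\frac12$, $|h|\le1/K$ and $0\le s\le1$, put $x^1=x-sh$, $x^2=x+(1-s)h$, and
\[
Q(x,h,s)=(1-s)u(x^1)+su(x^2)-u(x)-s(1-s)|h|\big(\omega(|h|)+m|x|^2\big).
\]
We claim that $Q\le0$. Granting this, take $x=0$, $s=\frac12$ and $h\to0$. We get $\lambda_1(0)\le2\omega'(0)=2e^{2KM}$, and the theorem follows because $|\lambda_n|\le\lambda_1$.

Suppose that $Q$ has a maximum $\kappa>0$, attained at $(x,h,s)$. The first three terms of $Q$ add up to at most $2Ms(1-s)|h|$, while $m/4=2M\le\omega(1/K)$. Therefore $|x|<\frac12$, $0<s<1$, and $0<r:=|h|<1/K$. Write
\[
e=h/r,\quad p=Du(x),\quad A=D^2u(x),\quad p^i=Du(x^i),\quad A_i=D^2u(x^i),
\]
and put $\bar p=(1-s)p^1+sp^2$ and $\bar A=(1-s)A_1+sA_2$. For a symmetric matrix $S$, let $S'$ be its restriction to $e^\perp$ as a quadratic form, and let $S'\oplus\mu$ be the block diagonal matrix on $e^\perp\oplus\re e$. The conditions $D_hQ=0$ and $D_xQ=0$ give
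\begin{equation}\label{first}
p^2-p^1\parallel e,\qquad|\bar p-p|=2s(1-s)rm|x|\le2Mr .
\end{equation}

\emph{Step 1. The endpoints.} Write $d_1=s|h|$ and $d_2=(1-s)|h|$. After division by $s(1-s)|h|$, the inequality $Q\le\kappa$ becomes
\[
\frac{u(x-d_1e)-u(x)-\kappa}{d_1}+\frac{u(x+d_2e)-u(x)-\kappa}{d_2}\le\omega(d_1+d_2)+m|x|^2,
\]
with equality at the maximum point. Multiply by $d_i$ and differentiate twice in $d_i$, keeping the other variables fixed. Since $\omega$ is concave, we obtain
\begin{equation}\label{ends}
A_i(e,e)\le2\omega'(r)+d_i\omega''(r)\le\mu_-:=2\omega'(r),\qquad i=1,2.
\end{equation}

\emph{Step 2. The middle point.} Let $v=v'+v_ee$ with $v'\perp e$. Along the path $t\mapsto(x+tv,h,s+tv_e/r)$, both endpoints $x^i$ move with velocity $v'$. We differentiate $Q$ twice along this path and use $(p^2-p^1)\cdot v'=0$:
\begin{align*}
0\ge{}&\bar A(v',v')-A(v,v)+\frac{2\omega(r)+2m|x|^2}{r}v_e^2\\
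&-4m(1-2s)v_e\,x\cdot v-2ms(1-s)r|v|^2 .
\end{align*}
Since $4m|v_e||x||v|\le2m|x|^2v_e^2/r+2mr|v|^2$, it follows that
\begin{equation}\label{mid}
\bar A'\oplus\mu_+\le A+20Mr\,I,\qquad\mu_+:=2\omega(r)/r .
\end{equation}

\emph{Step 3. The gain in phase.} Using $\log(1+t)\ge2t/(2+t)$, we have
\[
\frac1{\mu_-}=\frac K2(\ep+r)\le1,\qquad0<\frac1{\mu_+}\le\frac K2\Big(\ep+\frac r2\Big).
\]
Hence
\[
2\gamma:=\arctan\mu_+-\arctan\mu_-=\arctan\frac1{\mu_-}-\arctan\frac1{\mu_+}\ge\frac{Kr}8 .
\]
Define $\mu_0$ by $\arctan\mu_0=\arctan\mu_-+\gamma$.

The matrix $A_i'\oplus A_i(e,e)$ is the average of $A_i$ and its conjugate by the reflection in $e^\perp$. By Lemma \ref{concave}, its phase is at least $F(A_i)$. So \eqref{ends}, \eqref{lip} and the choice of $K$ give
\begin{align*}
F(A_i'\oplus\mu_0)&\ge F(A_i)+\gamma\\
&\ge\Theta(x,u(x),p^i)-(\nu_x+\nu_zM)r+\gamma>\Theta(x,u(x),p^i).
\end{align*}
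Thus $G(A_i'\oplus\mu_0)$ is finite and exceeds $f(x,u(x),p^i)$. By \eqref{conv} and Lemma \ref{concave},
\[
f(x,u(x),\bar p)\le(1-s)G(A_1'\oplus\mu_0)+sG(A_2'\oplus\mu_0)\le G(\bar A'\oplus\mu_0).
\]
Combining this with \eqref{mid} and \eqref{first}, we get
\begin{align*}
F(A)+20nMr\ge F(\bar A'\oplus\mu_+)&\ge\Theta(x,u(x),\bar p)+\gamma\\
&\ge F(A)-2\nu_pMr+\frac{Kr}{16}.
\end{align*}
This contradicts the choice of $K$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
In each case the right side of the equation is convex in $p$. Truncate it to take values in $[(n-1)\frac\pi2,n\frac\pi2]$. Then $u$ solves the truncated equation. The corresponding $f$ is a nondecreasing convex function, with values in $[0,\infty]$, of a convex function of $p$. So \eqref{conv} holds. Condition \eqref{lip} holds with $(\nu_x,\nu_z,\nu_p)$ equal to $|s_2|(RM,2,R)$, $(|\gamma_2|,0,|\gamma_3|)$, and $r_2(R,0,RM)$, respectively.
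\end{proof}

\section{Solutions with Large Hessian}\label{sec-ex}

In this section we prove the three parts of Theorem \ref{main3}.

\subsection{Necessity of condition \texorpdfstring{\eqref{conv}}{(1.7)}}
As in \cite{WdY}, we construct an analytic Lagrangian by the Cauchy-Kovalevskaya theorem and then rotate it. After a translation, a rotation, and the subtraction of an affine function from $u$, we may assume that $(x_0,z_0,p_0)=0$ and $f_{p_1p_1}(0)<0$. Write $x'=(x_2,\dots,x_n)$ and $x''=(x_2,\dots,x_{n-1})$.

Given $w(t,x')$ with $w_{tt}<0$, define its partial Legendre transform $u$ by
\[
x_1=-w_t,\qquad u=w-tw_t .
\]
Then $Du=(t,D_{x'}w)$ and $u_{11}=-1/w_{tt}$. The graph of $Du$ is obtained from the graph of $Dw$ by multiplying the first complex coordinate by $i$, and the orientations agree. Hence $F(D^2u)=F(D^2w)+\frac\pi2$ modulo $2\pi$. This identity is exact for diagonal $D^2w$, and so by continuity on the connected set of all symmetric matrices with $w_{tt}<0$. Thus \eqref{slag} becomes
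\begin{equation}\label{weq}
F(D^2w)=\Theta\big((-w_t,x'),\,w-tw_t,\,(t,D_{x'}w)\big)-\tfrac\pi2 .
\end{equation}
This equation makes sense for either sign of $w_{tt}$. On $\{x_n=0\}$ we prescribe
\[
w=-\frac\ep2t^2+\frac a2|x''|^2-c\Big(\frac{t^4}{12}+\frac{t^2|x''|^2}2\Big),\qquad w_n=0 .
\]
For large $a$, the number $\Theta(0)-\frac\pi2-(n-2)\arctan a$ lies in $(-\frac\pi2,\frac\pi2)$. So \eqref{weq} can be solved analytically for $w_{nn}$ near the initial jet. Treating $\ep$ as an additional variable, we obtain a solution $w$ that is analytic in $(t,x',\ep)$ near $0$.

On the $t$-axis $D^2w$ is diagonal. For $\ep=0$, equation \eqref{weq} gives
\[
w_{nn}(t,0)=\tan\Big[\Theta\big(\tfrac{ct^3}3e_1,\tfrac{ct^4}4,te_1\big)-\tfrac\pi2+\arctan(ct^2)-(n-2)\arctan(a-ct^2)\Big].
\]
Hence $w_{ttnn}(0)\to f_{p_1p_1}(0)$ as $a\to\infty$ and $c\to0$. Fix $a$ and $c>0$ so that $w_{ttnn}(0)<0$.

For every $\ep$, the Cauchy data show that at the origin the function $w_{tt}$ has value $-\ep$, gradient zero, and Hessian $\operatorname{diag}(-2c,\dots,-2c,w_{ttnn})$. So for all small $\rho>0$, the function $w_{tt}$ is concave and satisfies $w_{tt}\le-\ep$ on $\{|t|,|x'|\le\rho\}$ whenever $0<\ep\le\rho$. On this set, $(t,x')\mapsto(-w_t,x')$ is a diffeomorphism onto its image. Since $-w_t(\pm\rho,0)=\pm(\ep\rho+c\rho^3/3)$, the image contains a ball about $0$ that does not depend on $\ep$. On this ball the transforms $u_\ep$ solve \eqref{slag}, and their $1$-jets lie in $\mathcal O$ if $\rho$ is small. Finally, $\pd_{11}u_\ep(0)=1/\ep$. This proves (a).

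\subsection{The quadratic exponent}
For $0<\ep<1$, let $v$ be the even convex solution on $\re$ of
\[
v''=1+\frac1v,\qquad v(0)=\ep,\qquad v'(0)=0 .
\]
Choose $a$ with $(n-1)\arctan a=(n-1)\frac\pi2-\frac\pi4$. Let $\chi:\re\to(-\frac\pi8,\frac\pi4)$ be smooth with bounded derivatives, and equal to $\arctan\frac t{1+t}$ for $t\ge0$. Then $u_\ep=v(x_1)+\frac a2|x'|^2$ solves \eqref{slag} with the phase
\[
\Theta(x,z)=\frac{n\pi}2-\frac\pi4-\chi\Big(z-\frac a2|x'|^2\Big),
\]
which does not depend on $\ep$. Let $m=v'(1)$. Then $\frac12\le v(1)\le\ep+m$ and
\[
m^2=2(v(1)-\ep)+2\log(v(1)/\ep).
\]
So $m\to\infty$ as $\ep\to0$, and $m^2\le4m+2\log(1/\ep)$. Therefore $v''(0)>1/\ep\ge\exp(m^2/2-2m)$. Since $m\le M_\ep\le m+a$, this proves (b).

\subsection{The linear exponent}
We use the classical correspondence between harmonic functions and the two-dimensional Monge-Amp\`ere equation; the need for exponential growth in dimension two is well known. For $|x_2|\le1$, let $v$ be the Legendre transform in $q$ of $\ep\cosh q\cos x_2$:
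\[
v=x_1q-\ep\cosh q\cos x_2,\qquad x_1=\ep\sinh q\cos x_2 .
\]
Then $v$ is convex, $\det D^2v=1$, and $v_{11}(0)=1/\ep$. On the unit disc, $\sup|Dv|=\log(1/\ep)+O(1)$. For $\theta\in(0,\pi)$, the function
\[
\tilde v=\frac{v-\frac12\cos\theta\,(x_1^2+x_2^2)}{\sin\theta}
\]
satisfies $\det(I+iD^2\tilde v)=e^{i\theta}(\Delta v-2\cos\theta)/\sin^2\theta$, so it has phase $\theta$. Given $\Theta=\Tc+\delta$, choose $\theta\in(\delta,\pi)$, and then $a\in\re$ with $\theta+(n-2)\arctan a=\Theta$. The functions $u_\ep=\tilde v+\frac a2(x_3^2+\dots+x_n^2)$ prove (c).

\subsection{Remarks}\label{sec-rem}
Let $\Theta$ be analytic, with values in $[\Tc,n\frac\pi2)$ and with $p$ ranging over an open convex set. If \eqref{conv} fails, then Theorem \ref{main3}(a) applies at some point. Indeed, suppose that $D^2_pf\ge0$ wherever $f$ is finite. A convex function on a bounded interval cannot tend to $-\infty$ at an endpoint. So each $f(x,z,\cdot)$ is either identically $-\infty$, or finite and convex. Thus \eqref{conv} characterizes the analytic phases for which interior Hessian estimates hold.

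For $n=2$ and $\Theta>0$, equation \eqref{slag} can be written as $\det(D^2u-fI)=1+f^2$. Then \eqref{conv} is the weak form of the condition of Ma-Trudinger-Wang \cite{MTW}, and part (a) is an example of Heinz-Lewy type.

By Remark \ref{rem1}, part (a) applies to \eqref{tran} with $\gamma_3\ne0$, and to \eqref{s} with $s_2x_0\ne0$, at every point where the phase lies in $(\Tc,(n-1)\frac\pi2)$. The estimates of \cite{BSWY,BW2} rest on the Jacobi inequality \cite[Lemma 3.1]{BW2}. In Step 2.1 of its proof (arXiv version), the mean curvature component $H^1=\sum_ih_{ii1}$ is evaluated as $g^{11}\pd_1\Theta$, whereas it equals $\sqrt{g^{11}}\,\pd_1\Theta$. The error term $\lambda_1^2(H^1)^2$ is therefore of order $\lambda_1^2\Theta_{p_1}^2$. It is bounded when $\Theta$ does not depend on $p$, but not in general.

\section{Proof of the Hessian Estimates for Constant Phase}\label{sec-const}

\begin{proof}[Proof of Theorem \ref{main2}]
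By symmetry and scaling, we may assume $\Theta=\Tc+\delta$ with $\delta\ge0$, and $R=10$. In this proof we put $M=1+\|Du\|_{L^\infty(B_{10})}$, and the constants $C,c,C_i,c_i>0$ depend only on $n$. We keep the notation of Section \ref{sec-prel}. It suffices to show that $b(0)\le CM$.

\medskip
\emph{Step 1. An energy bound independent of $M$.} We claim that, for every $q\in\re^n$,
\begin{equation}\label{energy}
\int_{B_7}\big(1+|Du-q|^2\big)^{-\frac{n+1}2}\tau\,dv_g\le C .
\end{equation}

The polynomial $\Pi(t)=\prod_j(\lambda_j+t)$ satisfies $\Pi(i)=-Ve^{-i\delta}$ and $\operatorname{Im}(\Pi'(i)/\Pi(i))=-\tau$. This gives the trace identity of \cite{WaY}, in the form
\begin{equation}\label{trace}
\tau V=\operatorname{Im}\big(e^{i\delta}\Pi'(i)\big)\le\sin\delta\;\sigma_{n-1}+n\sum_{j=0}^{n-2}\sigma_j .
\end{equation}

To prove \eqref{energy}, we may subtract a linear function from $u$ and assume $q=0$. Let $\chi$ be smooth and convex, with $\chi(t)=0$ for $t\le-1$ and $\chi(t)=t$ for $t\ge1$. Put
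\[
\psi=a(|x|^2-64),\qquad\tilde u=\psi+\chi(u-\psi).
\]
Choose $a$ so large that $F(2aI)\ge\Theta$, $\tilde u=u$ on $B_7$, and $\tilde u=\psi$ near $\pd B_9$. Since $D^2\tilde u\ge\chi'D^2u+(1-\chi')2aI$, Lemma \ref{concave} gives $F(D^2\tilde u)\ge\Theta$.

Let $y=D\tilde u$ and $W=\sqrt{1+|y|^2}$, and evaluate $\sigma_j$ and $T_j$ at $D^2\tilde u$. For $1\le j\le n-1$,
\[
\operatorname{div}\big(W^{-j}T_{j-1}y\big)=jW^{-j-2}\big(\sigma_j+T_j(y,y)\big).
\]
On $\pd B_9$ we have $|W^{-j}T_{j-1}y|\le C$, however large $a$ is. Hence
\[
I_j:=\int_{B_9}W^{-j-2}\big(\sigma_j+T_j(y,y)\big)dx\le C .
\]
For $j\le n-2$, both terms of the integrand are nonnegative by Lemma \ref{alg}, so $\int_{B_9}W^{-n-1}\sigma_j\,dx\le C$. By Lemma \ref{alg}(3),
\[
\sin\delta\int_{B_9}W^{-n-1}\sigma_{n-1}\,dx\le\sin\delta\;I_{n-1}+\int_{B_9}W^{-n-1}T_{n-2}(y,y)\,dx\le C+I_{n-2}.
\]
Together with \eqref{trace}, these bounds prove \eqref{energy}.

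We also record some standard bounds for $u$ itself. For a cutoff $\eta\ge0$ and $1\le j\le n-1$,
\[
j\int\eta\sigma_j\,dx=-\int T_{j-1}(Du,D\eta)\,dx\le CM\int|D\eta|\sigma_{j-1}\,dx .
\]
By induction and \eqref{trace},
\begin{equation}\label{sig}
\int_{B_7}\sigma_j\,dx\le CM^j\quad(j\le n-1),\qquad\int_{B_7}\tau\,dv_g\le CM^{n-1}.
\end{equation}
Testing $\Dg(|x|^2+|Du|^2)=2n$ with $\phi^2$ gives the first inequality below, and the second then follows from \eqref{sig}:
\begin{equation}\label{poinc}
\int\phi^2dv_g\le CM^2\int|\dg\phi|^2dv_g\quad\text{for }\phi\in H^1_0(B_7),\qquad v_g(B_6)\le CM^{n+1}.
\end{equation}

\medskip
\emph{Step 2. The set where $\lambda_{n-2}$ is large has small capacity.} Write $\beta=b_k$. We claim that there are $C_1$ and $c_0$ with the following property. If $\ell\ge C_1M$ and $\delta\le e^{-\ell}$, then there is a Lipschitz function $\zeta\ge0$ with compact support in $B_5$ such that
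\begin{equation}\label{cap}
\zeta=1\ \text{ on }B_4\cap\{\beta\ge2\ell\},\qquad\int|\dg\zeta|^2dv_g\le e^{-c_0\ell}.
\end{equation}

We first prove an anisotropic Sobolev inequality. If $\phi$ is Lipschitz and compactly supported, with $0\le\phi\le1$, then
\begin{equation}\label{sob}
\Big(\int_{\{\phi=1\}}\sigma_k\,dx\Big)^{n-1}\le C\Big(\int|\dg\phi|\sqrt\tau\,dv_g\Big)^2\Big(\sum_{i<j}\int|d\phi\wedge dx_i\wedge dx_j|_g\,dv_g\Big)^k.
\end{equation}
For $I\subset\{1,\dots,n\}$ with $|I|=k$, let $\Phi_I=(z_1,\dots,z_n)$ be the map with $z_i=u_i$ for $i\in I$ and $z_i=x_i$ for the two other indices. Then $\sum_I\det D\Phi_I=\sigma_k$. For $0<t<1$, let $N_{I,t}(z)$ be the number of preimages of $z$ under $\Phi_I$ in $\{\phi>t\}$, counted with the sign of $\det D\Phi_I$. This is an integrable, compactly supported, integer valued function. By the area formula,
\[
\int_{\{\phi=1\}}\sigma_k\,dx\le\int_{\{\phi>t\}}\sigma_k\,dx=\sum_I\int N_{I,t}\,dz .
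\]
Let $\Omega_{I,i}$ be the wedge product of the one-forms $dz_j$, $j\ne i$, on $L$. For a test function $\psi$ on $\re^n$,
\[
\int N_{I,t}\,\pd_i\psi\,dz=\pm\int_{\{\phi>t\}}d\big((\psi\circ\Phi_I)\,\Omega_{I,i}\big).
\]
By Stokes' theorem and the coarea formula, the total variation $m_{I,i}(t)$ of $\pd_iN_{I,t}$ therefore satisfies
\[
\int_0^1m_{I,i}(t)\,dt\le\int|d\phi\wedge\Omega_{I,i}|_g\,dv_g .
\]
Since $N_{I,t}$ is integer valued, the product form of Gagliardo's inequality gives
\[
\int|N_{I,t}|\,dz\le\int|N_{I,t}|^{\frac n{n-1}}dz\le\prod_{i=1}^nm_{I,i}(t)^{\frac1{n-1}}.
\]
Choose $t$ so that $m_{I,i}(t)\le C\int_0^1m_{I,i}$ for all $I$ and $i$. Recall that $|du_j|_g\le1$ and $|dx_j|_g\le\sqrt\tau$. The form $\Omega_{I,i}$ has one factor of the type $dx_j$ for each of the two indices $i\notin I$, and two such factors for each of the $k$ indices $i\in I$. This proves \eqref{sob}.

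Next we compare $\tau V$ with $\sigma_k$. We have $\sin\alpha_1\le\dots\le\sin\alpha_n$. Since equality holds in \eqref{angles}, we also have $\sin\alpha_n\le\delta+(n-1)\sin\alpha_{n-1}$. Using $\lambda_k\ge1/\sqrt3$ and Lemma \ref{alg}(2), we get
\begin{equation}\label{tausig}
\tau V\le nV\sin^2\alpha_n\le n\delta V+C\prod_{i\le k}\sqrt{1+\lambda_i^2}\le n\delta V+C\sigma_k .
\end{equation}
If $C_1$ is large, then $n\delta\,v_g(B_6)\le e^{-\ell/2}$ by \eqref{poinc}.

We now set up the iteration. For $t\ge0$, define
\begin{gather*}
Y=\min\{\beta/\ell-1,\ 5-|x|\},\qquad E_t=\{Y>t\},\\
m(t)=\int_{E_t}\big(\tau+\ell^{-2}|\dg\beta|^2\big)dv_g .
\end{gather*}
The last integrand is at least $|\dg Y|^2$. By \eqref{hardy}, \eqref{tausig} and \eqref{sig},
\begin{equation}\label{m0}
m(0)\le C\int_{B_6}\tau\,dv_g\le CM^k .
\end{equation}
Let $0<h\le1$. Applying \eqref{hardy} to $\min\{1,(Y-t)_+/h\}$ gives
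\begin{equation}\label{cacc}
\int_{E_{t+h}}|\dg\beta|^2dv_g\le Ch^{-2}m(t).
\end{equation}
Apply \eqref{sob} to $\phi=\min\{1,(Y-t-h)_+/h\}$. The first integral on the right is at most $m(t)/h$. For the second, note that almost everywhere $dY$ equals $d\beta/\ell$ or $-d|x|$. On $E_0$ we have
\begin{align*}
|d\beta\wedge dx_i\wedge dx_j|_g&\le|\dg\beta|\,\tau,\\
\big|d|x|\wedge dx_i\wedge dx_j\big|_g&\le\sin\alpha_{n-2}\sin\alpha_{n-1}\sin\alpha_n\le e^{-\ell}\tau .
\end{align*}
By \eqref{cacc}, the Cauchy-Schwarz inequality and $\tau\le n$, the second integral is at most $Cm(t)/(h^2\ell)$. Writing $\mu(t)=m(t)/\ell^k$, we conclude that
\[
\int_{E_{t+2h}}\sigma_k\,dx\le Ch^{-2}m(t)\,\mu(t)^{\frac1{n-1}}.
\]
With \eqref{tausig} and \eqref{cacc}, this gives
\begin{equation}\label{rec}
\mu(t+2h)\le C_0h^{-2}\mu(t)\big(\mu(t)^{\frac1{n-1}}+\ell^{-2}\big)+e^{-\ell/2}.
\end{equation}

Put $t_0=0$, $t_{j+1}=t_j+2h_j$, and
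\[
h_j^2=4C_0\big((\ep_02^{-j})^{\frac1{n-1}}+\ell^{-2}\big),\qquad J=\lfloor c_1\ell\rfloor .
\]
Fix $\ep_0,c_1\in(0,\frac14)$, depending only on $n$, so small that $t_J\le\frac12$. If $C_1$ is large, then $\mu(0)\le\ep_0$ by \eqref{m0}, and $e^{-\ell/2}\le\ep_02^{-J-2}$. By \eqref{rec} and induction, $\mu(t_j)\le\ep_02^{-j}$ for $j\le J$. Hence $m(\frac12)\le\ell^k2^{-J}$. After increasing $C_1$ once more, the function $\zeta=\min\{1,4(Y-\frac12)_+\}$ satisfies \eqref{cap} with $c_0=c_1/2$.

\medskip
\emph{Step 3. A superharmonic function.} Let $0<\kappa\le1$, $\gamma=\kappa^3/(5n)$, and $\Lambda=\cot\gamma$. Let $\Omega$ be an open set on which $\max\{\delta,\alpha_{n-2}\}\ge\kappa$. We claim that for every unit vector $\xi$, the function
\[
w_\xi=\Lambda\,\big\langle(D^2u+\Lambda I)^{-1}\xi,\xi\big\rangle
\]
satisfies
\begin{equation}\label{wxi}
w_\xi>0,\qquad g^{ij}\xi_i\xi_j\le2w_\xi,\qquad\Dg w_\xi\le0\qquad\text{in }\Omega .
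\end{equation}

Put $a_j=\alpha_j+\gamma$. By \eqref{angles}, $\alpha_n\le\pi-\kappa$ and $2\alpha_{n-1}\le\pi-\kappa$. So $a_n<\pi$, and $a_j<\frac\pi2$ for $j<n$. In particular $0<\lambda_j+\Lambda\le2\Lambda(1+\lambda_j^2)$ for all $j$, which gives the first two claims.

For the third, diagonalize $D^2u$ at a point, and let $e$ be the constant vector equal to $(D^2u+\Lambda I)^{-1}\xi$ at that point. By \eqref{diff}, the matrix $S_{jl}=\sqrt{g^{jj}g^{ll}}\,u_{ejl}$ is trace free, and
\[
\Lambda^{-1}\Dg w_\xi=-\Dg u_{ee}+2\sum_{j,l}\frac{g^{ll}u_{ejl}^2}{\lambda_j+\Lambda}=-\sum_{j,l}(\cot a_j+\cot a_l)S_{jl}^2 .
\]
Here we used $\lambda_j-\frac{1+\lambda_j^2}{\lambda_j+\Lambda}=\cot a_j$. If $a_n\le\frac\pi2$, we are done. Otherwise it suffices to show that
\begin{equation}\label{tans}
\sum_{j<n}\tan a_j\le\tan(\pi-a_n).
\end{equation}
Indeed, \eqref{tans} implies $\cot a_j+\cot a_n\ge0$ for $j<n$. With the Cauchy-Schwarz inequality and $\operatorname{tr}S=0$, it also implies $\sum_j\cot a_j\,S_{jj}^2\ge0$.

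Now $\pi-a_n=\sum_{j<n}a_j+\delta-\kappa^3/5$, so \eqref{tans} holds if $\delta\ge\kappa$. Suppose instead that $\alpha_{n-2}\ge\kappa$. The function $\arctan s+\arctan t-\arctan(s+t)$ increases in $s,t>0$, and its value at $s=t=\kappa$ is
\[
\int_0^\kappa\frac{6t^2\,dt}{(1+t^2)(1+4t^2)}\ge\frac{\kappa^3}5 .
\]
Taking $s=\tan a_{n-2}$ and $t=\tan a_{n-1}$, and using the subadditivity of $\arctan$ for the remaining terms, we get $\arctan\sum_{j<n}\tan a_j\le\sum_{j<n}a_j-\kappa^3/5$. This gives \eqref{tans}, and \eqref{wxi} is proved.

\medskip
\emph{Step 4. A lower bound for superharmonic functions.} Let $w\in C^0(B_4)\cap H^1_{loc}(B_4)$ be positive and weakly superharmonic. Suppose that $g^{ij}\xi_i\xi_j\le2w$ in $B_4$ for some fixed unit vector $\xi$. We claim that
\begin{equation}\label{lower}
w\ge e^{-C_2M}\quad\text{in }B_1 .
\end{equation}

We may assume $\xi=e_1$. Fix $x_0\in B_1$ and write $Du-Du(x_0)=(t,y')$, so that $t$ is harmonic and $|t|\le2M$. Let $\eta$ be a cutoff supported in $B_3$ with $\eta=1$ on $B_2$, and put $\varphi=\eta e^{-|y'|}$. All integrals in this step are over $B_3$ with respect to $dv_g$. By \eqref{coords},
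\begin{equation}\label{ruled}
\begin{gathered}
|\dg t|^2=1-|\dg x_1|^2,\qquad|\langle\dg\varphi^2,\dg t\rangle|\le C|\dg x_1|,\\
|\dg\varphi|^2\le2\varphi^2+Ce^{-2|y'|}\tau .
\end{gathered}
\end{equation}
Summing \eqref{energy} over $q=Du(x_0)+je_1$, for integers $|j|\le2M$, we get
\begin{equation}\label{tube}
\int e^{-2|y'|}\tau\le CM .
\end{equation}

Let $\Psi=-\log w$, $\rho(t)=\sqrt{1+t^2}$, and $H(s)=e^s/(1+e^s)$. Then
\[
|H''|\le H'\le H\le e^s,\qquad\tfrac12\rho''+\rho'^2\ge\tfrac12 .
\]
Below, $H$ and its derivatives are evaluated at $s=\ep\Psi+\rho(t)-a$. Here $a$ is a real parameter, and $\ep=\ep(n)\le\frac14$ will be chosen.

Testing $\Dg w\le0$ with $\phi^2/w$ gives $\int\phi^2|\dg\Psi|^2\le4\int|\dg\phi|^2$. For $\phi=\varphi\sqrt{H'}$, we have
\[
4|\dg\phi|^2\le8H'|\dg\varphi|^2+4\varphi^2H'\big(\ep^2|\dg\Psi|^2+1\big).
\]
Hence, with $C$ independent of $\ep$,
\begin{equation}\label{cacc2}
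\int\varphi^2H'|\dg\Psi|^2\le C\int\varphi^2H'+C\int H'e^{-2|y'|}\tau .
\end{equation}
Next, test $\Dg t=0$ with $\varphi^2H\rho'$. By \eqref{ruled},
\[
\int\varphi^2\big(H\rho''+H'\rho'^2\big)\le\ep\int\varphi^2H'|\dg\Psi|+C\int H|\dg x_1| .
\]
The integrand on the left is at least $\frac12\varphi^2(H\rho''+H')$. In the first term on the right we use $|\dg\Psi|\le1+|\dg\Psi|^2$ and \eqref{cacc2}, and we fix $\ep$ so small that $\int\varphi^2H'$ is absorbed. In the last term, $|\dg x_1|\le\min\{1,\sqrt{2w}\}\le(2w)^\ep$, so $H|\dg x_1|\le2e^{3M-a}$. With \eqref{poinc}, we obtain
\begin{equation}\label{level}
\int\varphi^2H\rho''\le C\int H'e^{-2|y'|}\tau+CM^{n+1}e^{3M-a}.
\end{equation}

Let $a_0=\frac\ep2\log\frac1{2w(x_0)}$. We may assume $a_0>0$. For $a\le2a_0$, we have $H\ge\frac12$ on $\{w<2w(x_0)\}$. Also $\varphi^2\rho''\ge c$ on $D(x_0)$. So by \eqref{mvi}, the left side of \eqref{level} is at least $c$. Integrate \eqref{level} over $a\in[a_0,2a_0]$. At each point $\int_\re H'\,da=1$, so \eqref{tube} gives
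\[
c\,a_0\le CM+CM^{n+1}e^{3M-a_0}.
\]
Thus $a_0\le CM$, which proves \eqref{lower}.

\medskip
\emph{Step 5. Conclusion.} Let $\ell=C_3M$, with $C_3\ge C_1$ to be chosen. Take $\kappa=e^{-3\ell}$ in Step 3, so that $\Lambda\le5ne^{9\ell}$.

If $\delta>e^{-\ell}$, put $\Omega=B_4$ and $U=0$. If $\delta\le e^{-\ell}$, put $\Omega=B_4\cap\{\beta<3\ell\}$, and let $U$ minimize $\int|\dg U|^2dv_g$ among the functions in $H_0^1(B_5)$ with $U\ge\zeta$, where $\zeta$ is given by Step 2. The solution of this obstacle problem is continuous and weakly superharmonic \cite[Chapter 3]{HKM}, and its energy is at most that of $\zeta$. In both cases Step 3 applies on $\Omega$, since $\alpha_{n-2}\ge\sin\alpha_{n-2}=e^{-\beta}$. By \eqref{poinc} and \eqref{cap}, we can fix $C_3$ so that
\begin{equation}\label{small}
v_g\big(\{U>\tfrac12e^{-C_2M}\}\big)\le CM^2e^{2C_2M-c_0\ell}<\tfrac12|B_1| .
\end{equation}

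Apply \eqref{mvi} at the origin to the superharmonic function $e^{-b/(3k)}$. By \eqref{small}, there is a point $x_0\in B_1$ with
\[
b(0)\le b(x_0)+3k\log2,\qquad U(x_0)\le\tfrac12e^{-C_2M}.
\]
Since $U(x_0)<1$, we have $x_0\in\Omega$. Let $\xi$ be a unit eigenvector for $\lambda_1(x_0)$, and define
\[
w=\min\{1,\,w_\xi+U\}\ \text{ in }\Omega,\qquad w=1\ \text{ in }B_4\setminus\Omega .
\]
When $\delta\le e^{-\ell}$, we have $w\equiv1$ on the open set $B_4\cap\{\beta>2\ell\}$, which together with $\Omega$ covers $B_4$. So in both cases, \eqref{wxi} and $g^{ij}\xi_i\xi_j\le1$ show that $w$ satisfies the hypotheses of Step 4. By \eqref{lower},
\[
\frac{\Lambda}{\lambda_1(x_0)+\Lambda}=w_\xi(x_0)\ge\tfrac12e^{-C_2M}.
\]
Therefore $\lambda_1(x_0)\le2\Lambda e^{C_2M}\le e^{CM}$, and $b(0)\le k\,b_1(x_0)+3k\log2\le CM$.
\end{proof}

\subsection{Discussion}
The optimal exponent is $1$ for constant phases and $2$ for phases depending on $(x,u)$ or on $(x,u,Du)$. For nonconstant Lipschitz phases depending on $x$ alone, our results place it between $1$ and $2$, and we have not determined it. The proof above uses the constancy of the phase in Lemma \ref{jac} and in Steps 1--4.

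\end{document}
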